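\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\OO}{\widetilde{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\Delta}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\vup}{v^{\uparrow}}
\newcommand{\vdn}{v^{\downarrow}}

\title{Faster Algorithms for Convex Hull Problems in Even Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The convex hull of $n$ points in $\R^d$ can have $\Theta(n^{\lfloor d/2\rfloor})$ facets. Erickson [SoCG'96] showed that in odd dimensions, this many sidedness tests are needed even to count the facets or to decide whether they are all simplices. The even-dimensional case was left open. For every even constant $d\ge4$, we show that there is an $\eps>0$ such that
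\begin{itemize}
\item in $O(n^{d/2-\eps})$ expected time, one can decide whether the hull is simplicial, count its facets if it is, and compute its volume; and
\item every $d$-polytope with $n$ vertices has $O(n^{d/2-\eps})$ non-simplicial facets.
\end{itemize}
Both results follow from a structure theorem: around all but $O(n^{d/2-\eps})$ of its vertices, a simple $d$-polytope with $n$ facets is combinatorially a product of $d/2$ polygons, out to a polynomially large distance.
\end{abstract}

\section{Introduction}

\paragraph{Algorithms.}
Let $n$ points in $\R^d$ be given, with $d$ a constant. We consider three basic questions about their convex hull. How many facets does it have? Is it \emph{simplicial}, i.e., is every facet a simplex? What is its volume?

All three can be answered by constructing a triangulation of the boundary of the hull. For $d\ge4$ this takes $O(n^{\lfloor d/2\rfloor})$ time~\cite{ClaSho,ChzHull}, matching the size given by the upper bound theorem~\cite{McM}. Output-sensitive algorithms (e.g.,~\cite{Cha96}) do not help in the worst case. Since each answer is a single number or bit, however, one may hope to avoid the construction.

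Erickson~\cite{Eri} proved that the first two questions require $\Omega(n^{\lceil d/2\rceil-1}+n\log n)$ sidedness tests. This is tight for odd $d$. For even $d$ it leaves a gap of about a factor of $n$, and we know of no published algorithm that improves on $n^{d/2}$ by a polynomial factor.

We obtain such an improvement in every even dimension $d\ge4$. Our algorithm runs in $O(n^{d/2-\eps})$ expected time on the real RAM, for some $\eps=\eps(d)>0$, with no assumption on spread or bit length. It tests simpliciality and computes the volume for arbitrary inputs, and it counts facets whenever the hull is simplicial, in particular in general position. The constant $\eps$ is very small, and we do not determine the optimal exponent.

\paragraph{Combinatorics.}
Erickson's lower bound rests on polytopes with $\Omega(n^{\lceil d/2\rceil-1})$ non-simplicial facets. He asked how many such facets there can be in even dimensions~\cite{EriOpen}, and conjectured that $\Omega(n^2)$ is impossible for 4-polytopes and for 3-spheres. Nevo, Santos, and Wilson~\cite{NSW} refuted the conjecture for spheres, by constructing $(2k-1)$-spheres with $\Omega(n^k)$ non-simplicial facets. For 4-polytopes they obtained $\Omega(n^{3/2})$ and left the conjecture open. We prove an $O(n^{d/2-\eps})$ upper bound for polytopes of every even dimension.

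\paragraph{Techniques.}
We work with the dual polytope, an intersection of $n$ halfspaces in dimension $d=2k$. The simplest example with $\Theta(n^k)$ vertices is a product of $k$ polygons, whose vertices are described by $k$ lists of facets. Our main result (Theorem~\ref{thm:structure}) says that \emph{every} simple polytope with nearly $n^k$ vertices consists almost entirely of large pieces of this kind. The algorithm finds and certifies these pieces without visiting most of their vertices.

The proof combines a dimension count with Ramsey-type and counting arguments. Its starting point is P\'or's theorem on fast-growing subsequences of vector sequences~\cite{Por} (see also Bukh and Matou\v sek~\cite{BukMat}). The closest recent work we know of is the near-linear algorithm of Cheng, Mo, and Ding~\cite{CMD} for Euclidean minimum spanning trees in $\R^3$, a problem that lifts to halfspaces in $\R^4$. They too turn a small forbidden configuration into a global bound. Their configuration is metric and specific to $\R^3$, and we do not use their results.

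\paragraph{Paper organization.}
Section~\ref{sec:frames} develops the geometric tools. Sections~\ref{sec:sep} and~\ref{sec:structure} prove the structure theorem. The algorithm, in Section~\ref{sec:alg}, uses that theorem as a black box.

\section{Frames}\label{sec:frames}

\subsection{Preliminaries}

Throughout, $d=2k\ge4$ is a constant, $n$ is sufficiently large, and $\OO$ suppresses factors polynomial in $\log n$.

We identify a facet of a polytope $P$ with an affine function that vanishes on the facet and is nonnegative on $P$. A set of affine functions is \emph{generic} if any $d+1$ of them are linearly independent. The facets of a simple polytope can be made generic without changing its combinatorial type.

In a simple polytope we identify a face with the set of facets containing it. Thus a vertex $v$ is a $2k$-set, a $k$-face is a $k$-set, and $v-a$ is the edge at $v$ that \emph{leaves} the facet $a$. The \emph{size} of a face is its number of vertices. We use three standard facts.

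\begin{enumerate}
\item[(F1)] An $m$-dimensional polyhedron with $n$ facets has $O(n^{\lfloor m/2\rfloor})$ faces~\cite{McM}. So a simple $d$-polytope with $n$ facets has $O(n^k)$ faces, and any hyperplane meets $O(n^{k-1})$ of them.
\item[(F2)] Fix a generic linear height function on a simple $d$-polytope. Let $\vup$ and $\vdn$ be the sets of facets left by the ascending and the descending edges at $v$. Each of these sets determines $v$, since $v$ is the highest vertex of the face $\vup$ and the lowest vertex of the face $\vdn$ (cf.~\cite{Sei}). Hence $|\vup|=|\vdn|=k$ for all but $O(n^{k-1})$ vertices.
\item[(F3)] The vertices of a polytope that lie in a given halfspace induce a connected graph. In a polygon they form an arc.
\end{enumerate}

We also use the Loomis--Whitney inequality~\cite{LooWhi}: a finite set $S$ of $m$-tuples satisfies $|S|^{m-1}\le\prod_j|S_j|$, where $S_j$ is the projection that omits coordinate $j$.

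A \emph{grid} in a simple polytope consists of $k$ sequences of facets $a_{j,0},\ldots,a_{j,m_j}$ $(j=1,\ldots,k)$, all distinct, such that
\[ v_i=\bigcup_{j=1}^k\{a_{j,i_j-1},\,a_{j,i_j}\} \]
is a vertex for every $i=(i_1,\ldots,i_k)$ with $1\le i_j\le m_j$. We call $v_i$ a \emph{boundary} vertex if $i_j\in\{1,m_j\}$ for some $j$. Every other grid vertex has all its $2k$ neighbors in the grid. If all $m_j=2T+1$, the grid has \emph{radius} $T$, and its middle vertex is its \emph{center}.

Varying $i_j$ alone traces a path around a 2-face, called the \emph{polygon in direction $j$}. The sequences can therefore be recovered from one grid vertex and its $k$ pairs of facets, by walking around $k$ polygons.

\subsection{Existence and Properties}

A \emph{frame} of length $t$ consists of three affine functions $X,Y,Z$ and $t$ \emph{slots}
\[ R_l=\{x:\ X,Y,Z>0,\ \ Y/X\in I_l,\ \ Z/Y\in J_l\},\qquad l=1,\ldots,t. \]
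Here $I_l,J_l$ are bounded open intervals of positive reals with $\inf I_{l+1}\ge100\sup I_l$ and $\inf J_{l+1}\ge100\sup J_l$. The model is $(X,Y,Z)=(1,u,u^2)$ with $u$ growing rapidly. Slots are open and convex, and deleting slots leaves a frame.

\begin{lemma}\label{lem:frame}
For every $t$ there is a constant $C$ with the following property. For any generic sequence of $C$ affine functions on $\R^d$, there are a subsequence $b_1,\ldots,b_t$ and at most $(d+1)^3$ frames of length $t$ such that, if all $C$ functions are nonnegative at $x$ and $b_l(x)=0$, then $x$ is in slot $l$ of one of the frames.

Up to $O(1)$ choices, the frames are determined by the $C-t$ functions other than $b_1,\ldots,b_t$.
\end{lemma}

\begin{proof}
Let $D=d+1$. We first find a basis in which a subsequence has fast-growing coordinate ratios. This part is essentially P\'or's theorem~\cite{Por}; we include a proof because we need to know what the basis depends on.

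By Ramsey's theorem, pass to a long subsequence in which all $D\times D$ determinants $[\cdots]$, taken in order, have the same sign, say positive. For $1\le r<D$, write an increasing $(D+2)$-tuple as $(I,p,q,s,u,J)$ with $|I|=r-1$, and consider the cross ratio
\[ \frac{[I,p,s,J]\,[I,q,u,J]}{[I,p,q,J]\,[I,s,u,J]}. \]
Any five elements between $I$ and $J$, taken modulo $I\cup J$, can be scaled to lie in order on a line. If their gaps are $z_1,\ldots,z_4$, the first four have cross ratio at least $1+z_2/z_3$, and the last four at least $1+z_3/z_2$. One of these is at least 2. So, by Ramsey's theorem again, there is a long subsequence $g_1,\ldots,g_N$ in which all the cross ratios are at least 2.

For $0\le r<D$, let $f_r(g)=[g_1,\ldots,g_r,g,g_{N-D+r+2},\ldots,g_N]$. These linear forms are triangular on $g_1,\ldots,g_D$, so they are the coordinates in some basis $\xi_0,\ldots,\xi_{D-1}$ of the affine functions. Writing $f_r(s)=f_r(g_s)$, we have
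\[ g_s=\sum_r f_r(s)\,\xi_r,\qquad f_r(s)>0\qquad (D\le s\le N-D+1). \]
The quotient of the values of $f_r/f_{r-1}$ at $s+1$ and at $s$ is one of the cross ratios. Hence, for $p<r$, the ratio $f_r/f_p$ at least doubles at each step.

Fix a point $x$ and put $w_r(s)=f_r(s)|\xi_r(x)|$. These terms are not all zero. Call $s$ \emph{clean} if one term exceeds $D$ times every other term. By the doubling property, fewer than $\kappa$ indices are not clean, for a constant $\kappa=\kappa(D)$.

Suppose that all $g_s(x)\ge0$ and $g_l(x)=0$, with $l$ not too close to either end. Choose clean indices $s^-<l<s^+$ within distance $\kappa$ of $l$, and let $w_p$ and $w_q$ be their dominant terms. Then $\xi_p(x),\xi_q(x)>0$. Since $g_l(x)=0$, some $r$ has $\xi_r(x)<0$ and $w_r(l)\ge\max_i w_i(l)/D$. The ratio $w_r/w_p$ increases from $s^-$ to $l$, and $w_r/w_q$ decreases from $l$ to $s^+$, so $p<r<q$. With $(X,Y,Z)=(\xi_q,-\xi_r,\xi_p)$, the same comparisons give, at $x$,
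\[ \frac1D\frac{f_q}{f_r}(l-\kappa)<\frac YX<\frac1D\frac{f_q}{f_r}(l+\kappa),\qquad
D\frac{f_r}{f_p}(l-\kappa)<\frac ZY<D\frac{f_r}{f_p}(l+\kappa). \]
Take $b_1,\ldots,b_t$ to be functions $g_l$ with indices spaced $2\kappa+7$ apart. These intervals then define one frame for each triple $(p,r,q)$. The frames involve only the first and last $D-1$ functions and the functions $g_{l\pm\kappa}$.
\end{proof}

For a frame and an index $1<l<t$, put $X^l=(\inf I_l/10)\,X$ and $Z^l=Z/(10\sup J_l)$. In every slot, one of $X^l,Y,Z^l$ exceeds 10 times the other two. It is $X^l$ in the slots before $l$, $Y$ in slot $l$, and $Z^l$ in the slots after $l$.

Given $m$ frames and an index vector $\iota$, let $R_\iota$ be the intersection, over all $j$, of slot $\iota_j$ of frame $j$. For $\iota\in\{2,\ldots,t-1\}^m$, define an affine map to $\R^{2m}$ by
\[ \psi_\iota=(X_j^{\iota_j}-Y_j,\ Z_j^{\iota_j}-Y_j)_j. \]
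A set of index vectors \emph{surrounds} $\iota$ if it contains a product $\prod_j\{l_j^-,\iota_j,l_j^+\}$ with $l_j^-<\iota_j<l_j^+$.

\begin{lemma}\label{lem:stab}
If a convex set $K$ meets $R_{\iota'}$ for all $\iota'$ in a set surrounding $\iota$, then $\psi_\iota$ is onto, and it vanishes at a point of $K$ where all $Y_j$ are positive.
\end{lemma}

\begin{proof}
Pick a point of $K$ in each of the $3^m$ regions. A linear form in the $j$-th pair of coordinates is a combination of $X_j^{\iota_j},Y_j,Z_j^{\iota_j}$ whose coefficients sum to zero. If it is nonzero, it is positive in the slots where the function with the largest coefficient dominates. We can choose such a slot independently for each $j$. So every nonzero linear form on $\R^{2m}$ is positive at the image of one of our points. The origin is thus interior to the convex hull of the images.
\end{proof}

The next lemma is the dimension count: four dimensions leave no room for a halfspace that cuts only along the diagonal of two frames.

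\begin{lemma}\label{lem:diag}
Take two frames of a sufficiently large constant length $t$ on a 4-dimensional affine space, and points $x_{l,l'}\in R_{(l,l')}$ for $1\le l,l'\le t$. If an affine function $c$ is nonpositive at all $x_{l,l}$, then it is nonpositive at some $x_{l,l'}$ with $l\ne l'$.
\end{lemma}

\begin{proof}
Let $U_j$ be the span of $X_j,Y_j,Z_j$. By Lemma~\ref{lem:stab}, the four coordinates of $\psi_{(2,2)}$ together with either $Y_j$ are linearly independent. So $\dim U_j=3$, and $U_1+U_2$ is the whole 5-dimensional space of affine functions. Choose a nonzero $e\in U_1\cap U_2$.

Consider a nonzero combination of $X_j,Y_j,Z_j$. Any two of its nonzero terms come within a factor 4 of each other, in absolute value, in at most one slot, and they change order at most once. After dropping three slots, the rest therefore split into $O(1)$ intervals, on each of which one fixed term is at least 4 times the others.

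Restrict to a long interval of indices on which $e$ has such a dominant term in both frames, say a multiple of $M_j\in\{X_j,Y_j,Z_j\}$. We may assume $e>0$ there. Write $c=\lambda e+g_1+g_2$, where $g_j\in U_j$ has no $M_j$ term. Restrict further, so that each nonzero $g_j$ has a dominant term, a multiple of some $M_j'\ne M_j$. Then $g_j/e$ is within a factor 3 of a fixed multiple of $M_j'/M_j$. The latter ratio changes monotonically by a factor of at least 100 from slot to slot. Hence $g_j/e$ is monotone in the slot index, whichever points of the slots are used.

Take five consecutive indices with middle index $l_0$. For each $j$, two of the other four slots give values of $g_j/e$ no larger than any value in slot $l_0$. Choose one such index $l$ for $j=1$ and a different one $l'$ for $j=2$. Then $(c/e)(x_{l,l'})\le(c/e)(x_{l_0,l_0})\le0$.
\end{proof}

\section{Separating a Family of Facets}\label{sec:sep}

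Suppose that $k$ families of facets form nearly $n^k$ faces with one facet from each family. We show that, at a small loss, we can pass to a region in which two facets of the \emph{same} family rarely meet.

\begin{lemma}\label{lem:sep}
For every $\delta>0$ there is an $\eps>0$ such that the following holds. Let $P$ be a $d$-polytope with at most $n$ generic facets, and let $A_1,\ldots,A_k$ be disjoint sets of facets. Let $\TT\subseteq A_1\times\cdots\times A_k$ have at least $n^{k-\eps}$ tuples $\tau$, each with a point $x(\tau)\in P$ on all its facets.

Then there are a subset $\TT'\subseteq\TT$ with $|\TT'|\ge n^{k-\delta}$, a region $\Omega$ containing $x(\tau)$ for all $\tau\in\TT'$, and a partition of the set $A'$ of first coordinates of $\TT'$ into blocks of at most $\sqrt n$ facets, such that
\begin{enumerate}
\item[\rm(a)] $\Omega$ is defined by $O(1)$ strict linear inequalities and $O(\sqrt n)$ inequalities $p\ge0$ with $p\in A_1\setminus A'$;
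\item[\rm(b)] two functions from different blocks have no common zero in $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose constants in the following order: $\eta$ small in terms of $\delta$, then $M$ large, then $t$ large, and finally $\eps$ small. Constants hidden in $O(\eps)$ may depend on $t$.

\medskip\noindent{\sc Step 1:} common frames.
Let $C$ be a large constant. Consider configurations consisting of a facet $a\in A_1$ and, for each $j\ge2$, a sequence of $C$ distinct facets of $A_j$, such that all $C^{k-1}$ resulting tuples are in $\TT$. By the usual repeated application of Jensen's inequality~\cite{Erd}, there are at least $n^{1+C(k-1)-O(\eps)}$ configurations.

In each configuration, apply Lemma~\ref{lem:frame} to the $k-1$ sequences, with a length much larger than $t$. Color each tuple $\tau$ formed from the selected subsequences by the $k-1$ frames that the lemma assigns to $x(\tau)$. The number of colors depends only on $d$. The product Ramsey theorem gives $t$ facets in each sequence such that all their tuples have the same color. Keep only the corresponding frames and slots.

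By the pigeonhole principle, fix the positions of the selected facets, the facets in all other positions, and the $O(1)$ remaining choices. This fixes $k-1$ frames, indexed by $j=2,\ldots,k$, and leaves $n^{1+t(k-1)-O(\eps)}$ configurations. So there is a set $A\subseteq A_1$ of $n^{1-O(\eps)}$ facets, each occurring in $n^{t(k-1)-O(\eps)}$ of these configurations. Consequently:
\begin{quote}
$(*)$ For every $a\in A$ and every $\iota\in\{1,\ldots,t\}^{k-1}$, at least $n^{k-1-O(\eps)}$ tuples $\tau\in\TT$ begin with $a$ and have $x(\tau)\in R_\iota$.
\end{quote}

\medskip\noindent{\sc Step 2:} a common order.
Regard affine functions as linear functions on $\R^{d+1}$. For $\iota\in I:=\{2,\ldots,t-1\}^{k-1}$, let $L_\iota$ be the kernel of $\psi_\iota$. Slots are open, so by $(*)$ we can apply Lemma~\ref{lem:stab} to the relative interior of each facet $a\in A$. It follows that $\dim L_\iota=3$, and that $L_\iota$ contains a point $y_a$ at which $a$ vanishes while all other facets and all $Y_j$ are positive. The points $y_a$ are in convex position in a plane, so they define a cyclic order on $A$, up to reversal.

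This order does not depend on $\iota$. To see this, let a \emph{line} $\ell$ be a maximal subset of $I$ whose elements differ only in one coordinate $j$. The 2-dimensional subspace $N_\ell=L_\iota\cap\{Y_j=0\}$ is the same for all $\iota\in\ell$, because on it the two equations of frame $j$ reduce to $X_j=Z_j=0$. So the planes $E_\iota=L_\iota\cap\{Y_j=1\}$, $\iota\in\ell$, are all parallel to $N_\ell$. Scaling the points $y_a$ into $E_\iota$ preserves their cyclic order. It also shows that every $a\in A$ contributes an edge to the convex region of $E_\iota$ where all of $A$ is nonnegative. These edges are sorted by their normals $a|_{N_\ell}$, which do not depend on $\iota$. Thus the order is constant on each line, and hence on $I$.

For each line choose $o_\ell\in N_\ell$ with $a(o_\ell)\ne0$ for all $a\in A$. Cut the cyclic order at the two normal directions that annihilate $o_\ell$. Replace $A$ by the largest of the $O(1)$ resulting arcs. Now $A$ is linearly ordered, and after negating some of the $o_\ell$, all $a(o_\ell)$ are positive.

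Taking $o_\ell$ as the downward direction, the members of $A$ appear in order on a lower envelope of lines in $E_\iota$. The height of line $a$ above a point $x$ is $a(x)/a(o_\ell)$. Let $a<p<q$. A point on line $a$ that is not above line $p$ lies strictly on $p$'s side of the crossing of $p$ and $q$. So, for $\iota\in\ell$ and any $x\in L_\iota$ with all $Y_j(x)>0$,
\begin{equation}\label{eq:side}
a(x)=0,\quad p(x)\ge0\qquad\Longrightarrow\qquad p(x)<\lambda_\ell\,q(x),\qquad\text{where }\lambda_\ell=p(o_\ell)/q(o_\ell).
\end{equation}
Symmetrically, if $p<q<a$, then $a(x)=0$ and $q(x)\ge0$ imply $p(x)>\lambda_\ell\,q(x)$.

\medskip\noindent{\sc Step 3:} from the planes to the slots.
Fix two \emph{pivots} $p<q$ in $A$. For $\iota\in I$, let $\Lambda_\iota$ be the closed interval spanned by the $k-1$ numbers $\lambda_\ell$ with $\ell\ni\iota$. Choose at most $(k-1)M$ \emph{thresholds} so that each open gap between thresholds contains $\lambda_\ell$ for at most a $1/M$ fraction of the lines in each direction.

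Most intervals $\Lambda_\iota$ contain a threshold. For $k=2$ there is just one line, and all of them do. For $k\ge3$, let $\mu_{j,g}$ be the fraction of the lines in direction $j$ whose value lies in gap $g$. If $\Lambda_\iota$ has no threshold, then all the lines through $\iota$ belong to one gap. By Loomis--Whitney and the AM--GM inequality, the fraction of such $\iota$ is at most
\[ \sum_g\prod_{j=2}^k\mu_{j,g}^{1/(k-2)}\ \le\ M^{-1/(k-2)}\sum_g\frac1{k-2}\sum_{j=3}^k\mu_{j,g}\ \le\ M^{-1/(k-2)}. \]

Let $\lambda(\iota)$ be a threshold in $\Lambda_\iota$. It is undefined if there is none or if $\iota\notin I$. Say that a facet $a<p$ \emph{fails} at $\iota$ if $\lambda(\iota)$ is undefined, or if some $x\in R_\iota$ satisfies
\[ a(x)=0,\qquad p(x)\ge0,\qquad q(x)\ge0,\qquad p(x)\ge\lambda(\iota)\,q(x). \]
For $a>q$, reverse the last inequality.

Fix $a$ and a threshold $\lambda$. The displayed conditions with $\lambda$ in place of $\lambda(\iota)$ define a convex set. By~\eqref{eq:side}, whenever $\lambda(\iota)=\lambda$, this set contains no point of $L_\iota$ with all $Y_j>0$. By Lemma~\ref{lem:stab}, the set of failing $\iota$ with $\lambda(\iota)=\lambda$ surrounds none of its own elements. It therefore contains no $3\times\cdots\times3$ product, and has $o(t^{k-1})$ elements by Erd\H os's theorem~\cite{Erd}. Summing over the thresholds, each $a$ fails at no more than an $\eta$ fraction of all $\iota$.

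\medskip\noindent{\sc Step 4:} a search tree.
Build a binary tree of depth $h=\lceil\frac12\log_2n\rceil$ on $A$. At each internal node, remove the two middle facets as pivots, and pass the two remaining halves to the children. There are $O(\sqrt n)$ pivots. The other facets lie in leaves of size at most $\sqrt n$.

By averaging, for some $\iota$, at least half of the non-pivots fail at $\iota$ for at most $2\eta h$ of their $h$ ancestors. Define the \emph{signature} of such a facet to be its set of failing levels, together with the child it takes at each of these levels. There are at most $\sum_{i\le2\eta h}\binom hi2^i\le n^{\delta/2}$ signatures. Let $A'$ be the largest signature class, partitioned into blocks by the leaves. Let $\Omega$ be the part of $R_\iota$ where all pivots are nonnegative. Let $\TT'$ consist of the tuples that begin in $A'$ and have $x(\tau)\in R_\iota$. By $(*)$, we have $|\TT'|\ge n^{k-\delta/2-O(\eps)}\ge n^{k-\delta}$.

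Two facets of $A'$ in different leaves take different children at their lowest common ancestor. Their signatures agree, so neither fails there. A common zero in $\Omega$ would then satisfy both $p<\lambda(\iota)q$ and $p>\lambda(\iota)q$ for the pivots of that node. This proves~(b).
\end{proof}

\section{Structure of Even-Dimensional Polytopes}\label{sec:structure}

\subsection{Preliminaries}

We begin with a criterion for the existence of grids, which we will use twice. Suppose that some $k$-faces of a simple polytope are \emph{marked}. Call a vertex \emph{good} if its facets can be split into $k$ pairs so that the marked $k$-faces at the vertex are exactly the $2^k$ transversals of the pairs.

\begin{lemma}\label{lem:grid}
Let $P$ be a simple $d$-polytope with $O(n)$ facets, and let $B\ge n^{k-1}$. Suppose that $O(B)$ of its $k$-faces are unmarked and $O(B)$ of its vertices are not good. Then, for every $T\ge1$, all but $O(T^kB)$ vertices are centers of grids of radius $T$. All vertices of these grids are good, with the pairs given by the sequences.
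\end{lemma}

\begin{proof}
\emph{Pairs persist along edges.}
Let $v$ and $v-a+b$ be adjacent good vertices. The marked $k$-subsets of $v-a$ determine the partner of $a$, as the only facet common to all of them. They also determine the other pairs, as those pairs that never occur together. So $b$ takes over the partner of $a$, and the other pairs are unchanged.

\emph{Most marked faces have $2^k$ vertices.}
Let $S$ be a marked face with only good vertices. Color each facet of $S$ by its partner in the set $S$. This is well defined by the preceding paragraph, and every vertex of $S$ sees each color once. So each color class partitions the vertices of $S$, and has at least two members. By induction on the dimension, $S$ has size at least $2^k$, and equality forces all its 2-faces to be quadrilaterals.

Let $M$ be the number of marked faces. By (F2), there are at most $M+O(B)$ vertices. So there are at most $2^kM+O(B)$ incidences between good vertices and marked faces. On the other hand, $M-O(B)$ marked faces have only good vertices, and each of them accounts for at least $2^k$ incidences. Thus only $O(B)$ incidences involve a marked face that has size above $2^k$ or has a vertex that is not good. Call a good vertex \emph{perfect} if it lies in no such face. All but $O(B)$ vertices are perfect.

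At a perfect vertex $v$, all neighbors are good. Moreover, if $a$ and $b$ are in different pairs, then the 2-face $v-a-b$ lies in a marked face and is a quadrilateral.

\emph{Building the grids.}
A \emph{labeling} is a good vertex with its pairs listed as $(a_1,a_1'),\ldots,(a_k,a_k')$. The shift $g_j$ moves along the edge leaving $a_j$, and replaces the $j$-th pair by $(a_j',b)$, where $b$ is the entering facet. It is defined if the new vertex is good, and it is injective. At a perfect vertex, the quadrilaterals show that $g_j$ and $g_{j'}$ commute for $j\ne j'$, and that applying $g_{j'}$ does not change the facet entering under $g_j$.

For a labeling $v$, consider $g_1^{i_1}\cdots g_k^{i_k}v$ for $0\le i_j\le2T$. If one of these is undefined or imperfect, then a minimal such one is defined and imperfect. By injectivity, this happens for $O(T^kB)$ labelings. For all others, induction on $\sum_ji_j$ shows that the $j$-th pair depends only on $i_j$. This gives a grid of radius $T$, except that facets might repeat. The map from $v$ to the central labeling is injective, so all but $O(T^kB)$ vertices occur as centers.

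Two facets from different sequences occur in a common vertex, so they are distinct. Suppose that a facet repeats in sequence $j$. Then the polygons in direction $j$ close up within the grid. Take both facets of another pair of the center, and one facet from each of the remaining $k-2$ pairs. They form an unmarked $k$-face. The grid vertices on this face are closed under adjacency in the face, so its size is $O(T)$. Only $O(TB)$ vertices lie on such faces.
\end{proof}

\subsection{Excluding a Third Direction}

In a product of large polygons, at most two $k$-subsets of $k+1$ facets through a vertex are faces of constant size. The following theorem says that a third such subset is rare in every simple polytope.

\begin{theorem}\label{thm:third}
There is an $\eps_1>0$ such that the following holds. Let $P$ be a simple $d$-polytope with at most $n$ facets. Let $\TT$ be a set of tuples $(c,a_1,a_2,\gamma)$ of $k+1$ distinct facets with a common point, where $\gamma=(a_3,\ldots,a_k)$. If each of $(a_1,a_2,\gamma)$, $(c,a_1,\gamma)$, and $(c,a_2,\gamma)$ determines the tuple, then $|\TT|=O(n^{k-\eps_1})$.
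\end{theorem}

\begin{proof}
Let $\delta>0$ be a small constant, let $\eps_1$ be small in terms of $\delta$, and suppose that $|\TT|\ge n^{k-\eps_1}$. Make $P$ generic, and choose a common point $x(\tau)\in P$ for each tuple. By randomly partitioning the facets, we may assume at a constant-factor loss that the $k+1$ coordinates range over disjoint sets. Apply Lemma~\ref{lem:sep} $k$ times, with each of $a_1,\ldots,a_k$ in turn as the first coordinate. This leaves $|\TT|\ge n^{k-\delta}$. Give \emph{color} $j$ to the facets that still occur as $a_j$.

Let $P'$ be the polytope defined by the colored facets, the inequalities of the $k$ regions $\Omega$, and a large bounding simplex. We tighten the strict inequalities slightly and perturb the new functions. This keeps all $x(\tau)$ in $P'$, keeps $P'$ inside the $k$ regions, and makes all functions in use generic. In particular, $P'$ is simple, and no function $c$ vanishes at one of its vertices.

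Mark the $k$-faces of $P'$ that have one facet of each color. An unmarked $k$-face has one of the $O(\sqrt n)$ uncolored facets, or two facets from one block. So there are $O(n^{k-1/2})$ unmarked $k$-faces. A vertex $v$ is good if $\vup$ and $\vdn$ are both marked. By (F2), Lemma~\ref{lem:grid} applies with $B=n^{k-1/2}$, and sequence $j$ of each grid has color $j$.

For each $\tau$, the face $S(\tau)=\{a_1,\ldots,a_k\}$ of $P'$ contains $x(\tau)$. So $c$ takes both signs on its vertices. Choose a vertex $v(\tau)$ of $S(\tau)$ with $c<0$. Since $S(\tau)$ determines $\tau$, each vertex is chosen $O(1)$ times. Put
\[ K=n^{2\delta},\qquad T_0=n^{4\delta},\qquad T_1=n^{6\delta},\qquad T_2=n^{C_1\delta}, \]
where $C_1$ is a large constant depending only on $d$, and $\delta$ is small in terms of $C_1$. We discard four kinds of tuples, $O(n^{k-2\delta})$ of each kind.

\begin{enumerate}
\item Discard $\tau$ if $v(\tau)$ is not the center of a grid of radius $T_2$ from Lemma~\ref{lem:grid}. This removes $O(T_2^kn^{k-1/2})$ tuples. For the others, let $G(\tau)$ be the polygon in direction 2 through $v(\tau)$.

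\item A \emph{run} of $\tau$ consists of $T_0$ consecutive vertices of $G(\tau)$, starting at $v(\tau)$ and going either way. Discard $\tau$ if its function $c$ is nonpositive on an entire run.

To count these tuples, say that the run \emph{covers} $\tau'$ if $G(\tau')=G(\tau)$ and $v(\tau')$ is in the run. Cut the polygons into $O(n^k/T_0)$ arcs of at most $T_0$ vertices. In each arc, at most $2K$ tuples have a run covering fewer than $K$ tuples. This accounts for $O(Kn^k/T_0)$ tuples.

If a nonpositive run of $\tau$ covers $\tau'$, then the hyperplane $c$ meets $S(\tau')$, because $c(v(\tau'))\le0\le c(x(\tau'))$. By (F1), there are $O(n^k)$ such pairs $(c,S(\tau'))$. Each pair determines $G(\tau)$, hence $(a_1,\gamma)$ up to $O(1)$ choices, and hence $\tau$ up to $O(1)$ choices. So only $O(n^k/K)$ tuples have a nonpositive run covering at least $K$ tuples.

\item The \emph{window} of $\tau$ consists of the grid vertices obtained from $v(\tau)$ by changing $i_1$ and $i_2$ by at most $5T_1$. Consider all the frames that Lemma~\ref{lem:frame} produces from sequences of color-1 facets of the window, of length at most a suitable constant depending on $d$. Discard $\tau$ if one of their slots contains exactly one of two window vertices with the same $i_1$. Do the same with 1 and 2 interchanged.

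To count, cut the polygons $G(\tau)$ into $O(n^k/T_2)$ arcs of at most $T_2/2$ vertices. The windows of the tuples on one arc all lie in the grid of any one of them. They use the same $O(T_1)$ color-1 facets and the same $O(T_1)$ polygons in direction 2. There are $T_1^{O(1)}$ slots in question, and membership in each changes $O(1)$ times around each polygon, by (F3). So we discard $T_1^{O(1)}$ tuples per arc. The other direction is symmetric.

\item Discard $\tau$ if at most $T_1^3$ tuples of $\TT$ share its pair $(c,\gamma)$. This removes at most $T_1^3n^{k-1}$ tuples.
\end{enumerate}

There remain $\Omega(n^{k-\delta})$ tuples. Next we find many of them close together with the same $(c,\gamma)$.

Let $\tau$ be a surviving tuple, and consider the face $\gamma$ of $P'$ (all of $P'$ if $k=2$). In the grid of $\tau$, the vertices on this face form $2^{k-2}$ two-dimensional \emph{layers}, since each $i_j$ with $j\ge3$ has two possible values. Measure $i_1,i_2$ from the center. For $2\le r\le T_1$, the \emph{ring} of radius $r$ consists of the vertices in all layers with $\max\{|i_1|,|i_2|\}=r$. A ring is connected, and it separates its inside from the rest of the graph of the face $\gamma$. The inside contains all vertices of $S(\tau)$, so $c$ takes both signs there.

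Suppose that $c$ had only one sign on a ring. By (F3), all vertices of the face $\gamma$ with the opposite sign would be inside it. Every $S(\tau')$ with the same $(c,\gamma)$ has such a vertex, so there would be only $O(T_1^2)$ such tuples, contrary to step 4. Hence the hyperplane $c$ crosses an edge $e$ in every ring. Let $\tau$ charge these $\Omega(T_1)$ triples $(c,\gamma,e)$.

By (F1), there are $O(n^k)$ triples in total. So some triple is charged by $\Omega(n^{-\delta}T_1)$ tuples. Their vertices $v(\tau)$ are within distance $5T_1$ of each other in the face $\gamma$. A constant fraction of them lie in one layer, and thus in the window of a single surviving tuple. These tuples share $(c,\gamma)$, so their facets $a_1$ are distinct, and so are their facets $a_2$. We can therefore choose $\Omega(n^{-\delta}T_1/T_0)=\Omega(n^\delta)$ of them whose coordinates $i_2$ are pairwise at least $T_0$ apart.

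Take a large constant number of these tuples. Apply Lemma~\ref{lem:frame} to their facets $a_1$, and keep tuples whose vertices are assigned to the same frame. Repeat with the facets $a_2$. We obtain $\tau_1,\ldots,\tau_t$ and two frames with $v(\tau_l)\in R_{(l,l)}$. Let $x_{l,l'}$ be the window vertex with the coordinate $i_1$ of $v(\tau_l)$ and the coordinate $i_2$ of $v(\tau_{l'})$. By step 3, $x_{l,l'}\in R_{(l,l')}$.

The window lies in a 4-face. By Lemma~\ref{lem:diag}, $c(x_{l,l'})\le0$ for some $l\ne l'$. This vertex lies on $G(\tau_l)$, at least $T_0$ steps from $v(\tau_l)$ either way around. By (F3), $c$ is nonpositive on a run of $\tau_l$, contrary to step 2.
\end{proof}

\subsection{Structure Theorem}

\begin{theorem}\label{thm:structure}
For every $k\ge2$ there is an $\eps_2\in(0,1)$ such that, in any simple $2k$-polytope with at most $n$ facets and for any $T\ge1$, all but $O(T^kn^{k-\eps_2})$ vertices are centers of grids of radius $T$.
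\end{theorem}

\begin{proof}
Let $s=n^{\eps_1/(4k)}$ and $\alpha=1/(4k)$. By random sampling~\cite{ClaSho}, cover the polytope $P$ by $\OO((n/s)^k)$ simplices, each meeting at most $s$ facets (see (T1) in Section~\ref{sec:tools}). Each simplex contains at most $C_2s^k$ vertices of $P$, for a constant $C_2$. Call a $k$-face \emph{light} if its size is at most $C_2s^k$, and \emph{heavy} otherwise.

Mark the $k$-faces of size at most $\sqrt s$. There are $O(n^k/\sqrt s)$ unmarked $k$-faces. By Lemma~\ref{lem:grid}, it suffices to show that all but $n^{k-\Omega(1)}$ vertices are good.

Consider the $(k+1)$-sets of facets that have a common point and have three light $k$-subsets. Each light $k$-set is contained in $O(s^k)$ of them. So we can greedily select an $\Omega(s^{-k})$ fraction of them, no two sharing a light subset. By Theorem~\ref{thm:third}, there are $O(s^kn^{k-\eps_1})$ such sets in all. Discard the $O(s^{2k}n^{k-\eps_1})=O(n^{k-\eps_1/2})$ vertices that contain one. Also discard $v$ if $|\vup|\ne k$ or $\vup$ is heavy. By (F2), this removes $O(n^{k-1}+n^k/s^k)$ vertices.

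For every remaining $v$ and every $c\in\vdn$, we can now list $\vup$ as $(a_1,\ldots,a_k)$ so that
\begin{equation}\label{eq:heavy}
\vup-a_j+c\ \text{ is heavy for all }j\ge2.
\end{equation}

Fix one simplex $\D$ and consider the vertices in it. By (F1), applied to $P\cap\D$, only $O(s^{k-1})$ faces of $P$ meet $\partial\D$. These include all heavy faces with a vertex in $\D$. Call two facets \emph{friends} if they share at least $s^{k-1-\alpha}$ vertices in $\D$. A facet has $O(s^{k-1})$ vertices in $\D$, so it has $O(s^\alpha)$ friends.

We first show that $c$ and $a_1$ in~\eqref{eq:heavy} are usually friends. For a pair $\pi=(c,a_1)$, let $N_\pi$ be the number of tuples $(a_2,\ldots,a_k)$ arising with it. Let $N_{\pi,j}$ be the size of the projection of these tuples that omits $a_j$. By~\eqref{eq:heavy}, $\sum_{\pi,j}N_{\pi,j}=O(s^{k-1})$. By Loomis--Whitney, $\max_jN_{\pi,j}\ge N_\pi^{(k-2)/(k-1)}$ whenever $N_\pi>0$; this is trivial for $k=2$. Summing over pairs that are not friends,
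\[ \sum_\pi N_\pi\ \le\ (s^{k-1-\alpha})^{1/(k-1)}\sum_{\pi,j}N_{\pi,j}\ =\ O(s^{k-\alpha/(k-1)}). \]
Discard the corresponding vertices. Now every $c\in\vdn$ has a friend in $\vup$.

Call a $k$-set \emph{dependent} if two of its facets are friends or have a common friend. There are $O(s^{k-1+2\alpha})$ dependent sets among the facets meeting $\D$. Discard $v$ if $\vdn$ is dependent. For each remaining vertex, friendship gives a perfect matching between $\vdn$ and $\vup$.

Every $k$-subset of $v$ that is not a transversal of this matching is dependent. Discard the $O(s^{k-1/2+2\alpha})$ vertices that lie on marked dependent faces. Finally, $O(s^{k-1/2})$ unmarked $k$-faces have a vertex in $\D$, since each either lies in $\D$ or meets $\partial\D$. Each is a transversal for $O(s^{k\alpha})$ vertices, because the other $k$ facets of such a vertex are friends of its members. Discard these vertices too.

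All remaining vertices are good. We discarded $O(s^{k-\alpha/k})$ vertices per simplex, and thus $\OO(n^k/s^{\alpha/k})$ over all simplices.
\end{proof}

To treat non-simple polytopes, move the facets of $P$ outward by generic infinitesimal amounts. The result is a simple polytope $\widetilde P$ whose normal fan triangulates that of $P$. Each vertex of $\widetilde P$ tends to a vertex of $P$. Call an edge of $\widetilde P$ \emph{collapsed} if both ends tend to the same vertex. A vertex of $P$ is non-simple exactly when its normal cone is subdivided, that is, when it is the limit of a collapsed edge.

\begin{corollary}\label{cor:facets}
For any even constant $d\ge4$, there is an $\eps>0$ such that every $d$-polytope with $n$ vertices has $O(n^{d/2-\eps})$ non-simplicial facets.
\end{corollary}

\begin{proof}
We count the non-simple vertices $z$ of the dual polytope $P$. For each, choose an endpoint $v(z)$ of an edge of $\widetilde P$ that collapses to $z$.

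Suppose that $v(z)$ is a non-boundary vertex of a given grid of radius $T$. Then $z$ lies on three consecutive facets of one sequence. There are $O(T)$ such triples. Three facets of $P$ meet in a face of dimension at most $2k-3$. The point $z$ is a vertex of the polyhedron that the $O(T)$ halfspaces of the grid cut out in the affine hull of this face. By (F1), each triple yields $O(T^{k-2})$ points $z$, so the grid yields $O(T^{k-1})$.

There are $O(n^k)$ grids of radius $T$. If $v(z)$ is the center of a grid of radius $2T$, it is a non-boundary vertex of $\Omega(T^k)$ of them. So the number of non-simple vertices is $O(n^k/T+T^kn^{k-\eps_2})$. Take $T=\lceil n^{\eps_2/(k+1)}\rceil$.
\end{proof}

\section{Convex Hull Problems}\label{sec:alg}

\subsection{Preliminaries}\label{sec:tools}

Let $P$ be a simple $d$-polytope given as an intersection of $n$ halfspaces. We use three known tools.

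\begin{enumerate}
\item[(T1)] For $s=n^\beta$ with constant $0<\beta<1$, we can cover $P$ by $\OO((n/s)^k)$ interior-disjoint simplices, each contained in the interior of all but at most $s$ of the halfspaces. The simplices and their lists of exceptional halfspaces can be computed in $\OO(n(n/s)^{k-1})$ expected time, by triangulating the polytope of a random sample~\cite{ClaSho}. After slightly enlarging and perturbing the triangulation, the simplices are in general position with respect to $P$.
\item[(T2)] For any sufficiently small constant $\theta>0$, after $O(n^{k-\theta})$ preprocessing time, membership, ray shooting, and linear programming queries in $P$ take $O(n^\theta)$ time~\cite{AgaMat,MatSch,Mat}. In particular, we can move from a vertex to a neighbor in this time.
\item[(T3)] Fix a predicate that is a Boolean combination of $O(1)$ polynomial inequalities of constant degree. Given two sets of at most $L$ and at most $L^{k-1}$ objects of constant description, we can decide in $O(L^{k-\zeta})$ time whether some pair satisfies the predicate, for a constant $\zeta>0$.
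\end{enumerate}

For (T3), split the first set into groups of $L^{2\zeta}$ objects. Linearize the predicate, and build a point location structure~\cite{ChzCut} for the hyperplane arrangement of each group, storing the answer for each face. This takes $O(L)$ time per group if $\zeta$ is small. Then locate each object of the second set in each arrangement.

All perturbations are symbolic~\cite{EdeMuc}. A perturbed predicate is an ordinary predicate in the input coordinates and the indices of the halfspaces, so (T3) still applies.

Walking around $k$ polygons produces a candidate for a grid. The difficulty is to certify the candidate in less time than its number of vertices. We do so by a local-to-global argument, in the spirit of convexity checkers~\cite{Meh}.

\begin{lemma}\label{lem:verify}
Let $\D$ be a simplex in general position that contains no entire facet of $P$, and let $Q=P\cap\D$. Take $k$ sequences $a_{j,0},\ldots,a_{j,m_j}$ of distinct facets of $P$. They form a grid of $Q$ if and only if the following hold:
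\begin{enumerate}
\item[\rm(a)] For every index vector $i$, the corresponding $2k$ hyperplanes meet in a single point $p_i$, interior to $\D$. Moreover, $a_{j,r}(p_i)>0$ for every $j$ and every valid index $r\in\{0,\,i_j-2,\,i_j+1,\,m_j\}$ other than $i_j-1$ and $i_j$.
\item[\rm(b)] For every boundary index vector $i$, we have $p_i\in Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Necessity is clear. For sufficiency, we first show that each $p_i$ strictly satisfies all the inequalities in the sequences other than its own $2k$.

Fix all coordinates except $i_j$, obtaining a planar chain $p_1,\ldots,p_m$. By the conditions for $r=i_j-2$ and $r=i_j+1$, the chain always turns the same way, say left, with the positive side of each edge on its left. By (b) and simplicity, $p_1$ is strictly to the left of all edges not incident to it. So the directions from $p_1$ to $p_2,\ldots,p_m$ rotate counterclockwise. They stay in the halfplane $a_{j,0}>0$, so the total rotation is less than $\pi$. The closed chain is thus a simple polygon with all angles below $\pi$, and is convex. Together with the conditions for $r=0$ and $r=m_j$, this proves the claim.

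Let $Q'$ be the part of $\D$ that satisfies the inequalities in the sequences. Each $p_i$ is a simple vertex of $Q'$. If $i$ is not a boundary index vector, the neighbors of $p_i$ in $Q'$ are the $2k$ points with adjacent index vectors.

Suppose that some $p_i$ violates a facet $h$ of $Q$. By (b) and simplicity, $h$ is positive at all the boundary points. By (F3), every vertex of $Q'$ with $h\le0$ is then a non-boundary point $p_{i'}$. So $Q'\cap\{h\le0\}$ lies in the convex hull of the points $p_{i'}$ and their neighbors, which is interior to $\D$. But this set contains the facet $h$ of $Q$. That facet therefore misses $\partial\D$, and is an entire facet of $P$, a contradiction.
\end{proof}

\subsection{Algorithm}

\begin{theorem}\label{thm:alg}
For every $k\ge2$ there are constants $\eps,\beta>0$ such that the following holds with $T=n^\beta$. Given a simple $2k$-polytope $P$ as an intersection of $n$ halfspaces, we can partition its vertices into single vertices and grids in $O(n^{k-\eps})$ expected time. The expected number of grids is $\OO((n/T)^k)$. Each is given by sequences of length $\OO(T)$, together with an extension to a grid with two more facets at both ends of each sequence.
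\end{theorem}

\begin{proof}
Apply (T1) with $s=n^{1/3}$. By $n$ linear programming queries, find one vertex on each facet of $P$. At most $n$ simplices contain one of these vertices. For them we list all vertices explicitly, in $O(ns^k)=O(n^{k-1/3})$ total time.

Every other simplex $\D$ satisfies the hypothesis of Lemma~\ref{lem:verify}. The polytope $Q=P\cap\D$ is defined by $O(s)$ halfspaces, and the vertices of $P$ in $\D$ are the vertices of $Q$ not on $\partial\D$. Put
\[ T=s^{\eps_2/(3k)},\qquad L=\lceil4kT\ln s\rceil. \]
Build the structure of (T2) for $Q$, with $s^\theta=\sqrt T$. Make each halfspace a \emph{wall} independently with probability $1/T$.

A \emph{tile} is a grid of $Q$ with all $m_j\le L$ such that
\begin{itemize}
\item the first and last facets of each sequence are walls, and no others are; and
\item it extends, by two facets at both ends of each sequence, to a grid that uses no facet of $\D$.
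\end{itemize}
Distinct tiles have no vertex in common. Indeed, at a vertex $v$ of a tile, the 2-face $v-a-b$ is a quadrilateral if $a$ and $b$ are in different sequences, and has at least six edges otherwise. So $v$ determines its pairs, and the walls determine the sequences.

To find the tile containing a given vertex, if there is one, try all $O(1)$ pairings. For each, walk around the $k$ polygons in both directions until two steps past the nearest walls, giving up after $L+2$ steps. Check the extended sequences with Lemma~\ref{lem:verify}, using (T3) for condition (a) and $O(L^{k-1})$ membership queries for condition (b). One such test takes time
\[ O(L^{k-\zeta}+L^{k-1}\sqrt T)=\OO(T^{k-\zeta'}),\qquad\zeta'=\min\{\zeta,1/2\}. \]

Now search the graph of $Q$, starting from any vertex. On reaching an unrecorded vertex, run the test.
\begin{enumerate}
\item If the vertex is in no tile, record it as single and visit its neighbors.
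\item Otherwise, output its tile, record the boundary vertices of the tile, and visit their neighbors outside the tile.
\end{enumerate}

\medskip\noindent\emph{Correctness.}
A tile can be entered or left only through its boundary vertices. Since the graph is connected, every tile and every single vertex is found exactly once.

\medskip\noindent\emph{Analysis.}
Each tile has a corner vertex lying on $k$ walls, so the expected number of tiles is $O(s^k/T^k)$. A vertex can be single for only three reasons.
\begin{itemize}
\item It is not the center of a grid of radius $L+3$. By Theorem~\ref{thm:structure}, there are $O(L^ks^{k-\eps_2})$ such vertices.
\item Its grid uses a facet of $\D$. Then it is within $O(L)$ steps, along a polygon, of a vertex on $\partial\D$. There are $O(Ls^{k-1})$ such vertices.
\item In one of the $2k$ directions there is no wall among the first $\lfloor L/2\rfloor$ facets. This has probability $O(s^{-2k})$.
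\end{itemize}
So the expected number of tests is $O(s^k/T^k)$, and the expected time for $\D$ is $\OO(s^k/T^{\zeta'})$. Summing over all simplices gives $\OO(n^k/T^{\zeta'})$. The initial uses of (T1) and (T2) also take $n^{k-\Omega(1)}$ time.
\end{proof}

\begin{corollary}\label{cor:main}
For any even constant $d\ge4$, there is an $\eps>0$ such that, given $n$ points affinely spanning $\R^d$, we can do the following in $O(n^{d/2-\eps})$ expected time: decide whether their convex hull is simplicial, count its facets if it is, and compute its volume.
\end{corollary}

\begin{proof}
Remove the non-extreme points in $O(n^{2-2/(k+1)+\theta})$ time~\cite{Mat}, and move the origin into the interior of the hull. Let $P$ be the dual polytope, defined by $p\cdot x\le1$ for each remaining point $p$. Apply Theorem~\ref{thm:alg} to $\widetilde P$.

\emph{Simpliciality.}
The hull is simplicial if and only if $\widetilde P$ has no collapsed edge. An edge is collapsed exactly when the $d+1$ unperturbed hyperplanes at its ends have a common point. Test the edges at single vertices directly, using (T2) with a sufficiently small $\theta$. The edges at the vertices of a grid are described by its extension, and are tested by $O(1)$ calls to (T3). This costs $\OO((n/T)^k\,T^{k-\zeta})$ over all grids.

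\emph{Facets.}
If the hull is simplicial, its facets correspond to the vertices of $\widetilde P$. A grid contributes $\prod_jm_j$ of them.

\emph{Volume.}
A vertex of $\widetilde P$ corresponds to $d$ input points $p_1,\ldots,p_d$. The simplices that these $d$-tuples form with the origin triangulate the hull, and have volumes $|\det(p_1,\ldots,p_d)|/d!$.

In a grid, let $p_{j,i}$ be the point corresponding to $a_{j,i}$, and list each pair in sequence order. Then all the determinants have the same sign. Indeed, replacing $p_{j,i-1}$ by $p_{j,i+1}$ reverses the sign, because adjacent simplices lie on opposite sides of their common face, and reordering the pair reverses it again. The total contribution of the grid is therefore
\[ \frac1{d!}\left|\,\bigwedge_{j=1}^k\ \sum_{i=1}^{m_j}p_{j,i-1}\wedge p_{j,i}\,\right|, \]
which can be evaluated in $\OO(T)$ time.
\end{proof}

\section{Remarks}

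\paragraph{On the algorithm.}
Theorem~\ref{thm:alg} also lets us maximize a rational function of constant degree over the vertices of a simple $2k$-polytope in $O(n^{k-\eps})$ expected time, with $\eps$ now depending on the degree as well. In (T3), one uses the arrangement defined by all pairwise comparisons within a group, and stores the best object for each face.

The saving $\eps$ is governed by the Ramsey numbers in Lemmas~\ref{lem:frame} and~\ref{lem:sep}, so the algorithm is of theoretical interest only. Most of the gap between $n^{d/2}$ and Erickson's lower bound remains.

\paragraph{On the structure theorem.}
Both evenness and convexity matter. The analog of Corollary~\ref{cor:facets} with exponent $\lfloor d/2\rfloor-\eps$ fails in odd dimensions~\cite{Eri}, and the corollary fails for polyhedral spheres~\cite{NSW}. The construction of Nevo, Santos, and Wilson also gives simple 4-polytopes with $\Omega(n^{3/2})$ triangular 2-faces, so $\eps_2\le1/2$ for $k=2$. It would be interesting to determine the best $\eps_2$ for each $k$.

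\end{document}
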